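\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\tate}[1]{\langle #1\rangle}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\newcommand{\rH}{\mathrm{H}}
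\newcommand{\bR}{\mathbf{R}}
\newcommand{\kk}{\tilde{k}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}

\title{Compactification of pseudoconcave rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the non-Archimedean counterpart of the filling theorem of Rossi and Andreotti--Siu. Over any complete non-trivially valued field, a normal strongly pseudoconcave domain of dimension at least three can be made proper by attaching one affinoid along its boundary. We deduce Andreotti--Grauert finiteness for such domains, and show that the filling theorem fails in dimension two over every such field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

One of the basic existence theorems of complex analytic geometry, due to Rossi \cite{Ros65} and Andreotti--Siu \cite{AS70}, says that in dimension at least three a strongly pseudoconcave hole in a complex manifold can be filled by a normal Stein space. No ambient space is given in advance, so the missing piece has to be built from functions on a neighbourhood of the boundary. In dimension two there are counter-examples, and positive results need further hypotheses \cite{MD06,BrL10}.

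In rigid analytic geometry, smooth affinoid curves were compactified by van der Put \cite{vdP80}. In higher dimensions there is a well developed theory of extending functions, subspaces and coherent sheaves across a hole in a \emph{given} space, for which see L\"utkebohmert \cite{Lut22}. To our knowledge, however, there has been no counterpart of Rossi's theorem, in which the space itself is to be extended. This article provides one, with no restriction on the characteristic, the residue field or the value group.

Strong pseudoconcavity is expressed through formal models, as is usual for positivity in non-Archimedean geometry. Let $\Omega$ be the tube of a proper closed subset $Z$ of the special fibre of a formal model, and let $V$ be the closure of the complement of $Z$. The boundary of $\Omega$ specialises into $V\cap Z$. We call $\Omega$ a \emph{strongly pseudoconcave domain} if, for some model, $V\cap Z$ supports a Cartier divisor on $V$ with ample normal bundle (Definition \ref{defn: concave}). This normal bundle plays the part of the Levi form.

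\begin{theoremu}[\ref{theo: main}, \ref{prop: converse}, \ref{cor: AG}]
Let $X$ be a quasi-compact separated rigid space of pure dimension $n\geq 3$ which is normal, or more generally $(S_2)$, and let $\Omega\subset X$ be a strongly pseudoconcave domain. Then some open neighbourhood $X'$ of $\overline{\Omega}$ admits an open immersion into a proper rigid space $\widehat X$, such that:
\begin{enumerate}
\item there is an affinoid open $Y\subset\widehat X$ with $\widehat X=X'\cup Y$ and $\Omega=\widehat X\setminus\overline Y$;
\item $\widehat X$ is $(S_2)$ of pure dimension $n$, is normal if $X$ is, and is smooth outside a finite set if $X$ is smooth;
\item for every $(S_2)$ coherent sheaf $\sF$ on $X$, the restriction $\sF|_{X'}$ extends to a coherent sheaf on $\widehat X$, and if $\sF$ has depth $\geq q$ at all classical points, then $\rH^i(\Omega,\sF)$ is finite dimensional for $i\leq q-2$.
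\end{enumerate}
Conversely, in an equidimensional proper rigid space, the complement of the closure of an affinoid open is a strongly pseudoconcave domain.
\end{theoremu}

Thus in dimension at least three, strong pseudoconcavity is an intrinsic characterisation of complements of affinoids. The bound on the dimension is sharp: over every ground field there is a smooth strongly pseudoconcave surface which is not an open subspace of any proper rigid space (Theorem \ref{theo: counter}). In dimension two we show that the obstruction to filling is the failure of a first cohomology group to be Hausdorff (Theorem \ref{theo: fill}), in analogy with \cite{BrL10}.

The proof reduces to extending a formal scheme $\fr S$, whose reduced special fibre is finite over $\A^n\setminus\{0\}$, across the puncture. It is classical that deformations extend across a point at which the special fibre has depth at least three, see \cite{Art76,Kol95}. We have no such control. Even if the generic fibre is smooth, the special fibre can be non-reduced and fail $(S_2)$, and the space of obstructions to lifting functions can be infinite dimensional. Grothendieck's finiteness theorem \cite[VIII.2.3]{SGA2} does not apply directly either, because it presupposes the ring that we want to construct.

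Instead, we construct for each $m$ a finite projection of $\fr S$ to punctured affine space modulo the $m$-th power of a pseudo-uniformiser. These projections are not compatible with one another. However, the failure of reflexivity of the pushforward of $\cO$ does not depend on the projection, and is therefore bounded uniformly in $m$. This bounds the torsion in $\rH^1(\fr S,\cO)$. Bounded torsion in turn allows us to lift functions, a mechanism also used by Bhatt and de Jong \cite{BdJ14} in the presence of an ambient ring.

We only treat domains which come with a neighbourhood of their boundary. We make no claim about increasing unions of such domains, or about weakly pseudoconcave boundaries.

The article is arranged as follows. In \S\ref{sec: alg} we collect the commutative algebra needed over a valuation ring which may not be Noetherian. In \S\ref{sec: shells} we solve the extension problem for $\fr S$, and in \S\ref{sec: concave} we deduce the compactification theorem and its converse. In \S\ref{sec: coh} we use cohomology with supports to prove the finiteness theorem. The two dimensional counter-example occupies \S\ref{sec: counter}.

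\subsection*{Notation and conventions}

Throughout, $k$ is a field which is complete for a non-trivial non-Archimedean absolute value, $k^\circ$ is its ring of integers and $\kk$ its residue field. We fix $\varpi\in k$ with $0<|\varpi|<1$, and put $\Lambda_m=k^\circ/\varpi^m$ for $m\geq1$. For a module or sheaf $M$ over $k^\circ$ we write $M_m=M/\varpi^mM$. Unless otherwise stated, torsion means $\varpi$-power torsion. We write $z=(z_1,\ldots,z_n)$.

A rigid space is a separated adic space locally of finite type over $k$, and closures are taken in the adic space. Formal schemes are quasi-compact, separated, flat and topologically of finite type over $k^\circ$. For such an $\fr X$, we write $X$ for the generic fibre, $X_m$ for the reduction modulo $\varpi^m$, $X_s$ for the \emph{reduced} special fibre, and $\mathrm{sp}\colon X\to X_s$ for specialisation. The tube $\tube{Z}$ of a closed subset $Z\subset X_s$ is the interior of $\mathrm{sp}^{-1}(Z)$. The space $X$ is proper if and only if $X_s$ is \cite{Lut90,Tem00}, and coherent sheaves on it then have finite dimensional cohomology \cite{Kie67a}.

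We use the following facts from \cite[\S7.3]{Bos14} without comment. Topologically finitely presented $k^\circ$-algebras, and in particular finitely presented $\Lambda_m$-algebras, are coherent. A finite module over such an algebra has bounded torsion, and is finitely presented if it is torsion free.

A finite module $M$ over a Noetherian ring $A$ is $(S_2)$ if $\operatorname{depth}M_{\fr p}\geq\min(2,\dim A_{\fr p})$ for all primes $\fr p$. For coherent sheaves and rigid spaces the condition is imposed on affinoid opens. If $T\to A$ is a finite map between affinoid algebras of the same pure dimension, with $T$ regular, then a prime of $A$ has the same height as its contraction to $T$. Hence $M$ is $(S_2)$ over $A$ if and only if it is reflexive over $T$.

\section{Commutative algebra}\label{sec: alg}

In this section we prove two finiteness statements over $\Lambda_m$, and then study the dependence of biduality on $m$ and on the choice of a finite projection.

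\subsection{Punctured affine space}

Fix $m\geq 1$ and $n\geq2$, and put $\Lambda=\Lambda_m$, $R=\Lambda[z]$ and $U_m=\Spec R\setminus V(z)$. The usual \v{C}ech computation gives $\rH^0(U_m,\cO)=R$, and $\rH^1(U_m,\cO)=0$ if $n\geq3$.

\begin{lemma}\label{lemma: z torsion}
Let $Q$ be a finitely presented $R$-module. The submodule $\Gamma_z(Q)$ of elements killed by a power of the ideal $(z)$ is a finite $\Lambda$-module.
\end{lemma}

\begin{proof}
It is enough to show that a single power $(z)^e$ kills $\Gamma_z(Q)$. Indeed, $\Gamma_z(Q)$ is then the kernel of $(z_1^e,\ldots,z_n^e)\colon Q\to Q^n$, so it is finite over $R$ by coherence, and therefore finite over $\Lambda$.

Write $Q=P/N$ with $P$ finite free over $k^\circ\tate z$. Then $N$ is finitely presented and flat over $k^\circ$, and multiplication by $\varpi^m$ embeds $Q$ in $N_m$. We may thus assume that $Q$ is flat over $\Lambda$. By \cite[IV, 11.2.6]{EGA} we have $Q=Q_0\otimes_{\Lambda_0}\Lambda$, where $\Lambda_0\subset\Lambda$ is a finitely generated subring and $Q_0$ is a finite $\Lambda_0[z]$-module which is flat over $\Lambda_0$. Every non-unit of $\Lambda$ is nilpotent, so after localising we may assume that $\Lambda_0$ is Artinian local, with maximal ideal $\fr m_0$.

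Tensoring the finite filtration $\{\fr m_0^j\Lambda\}$ with $Q_0$ gives a finite filtration of $Q$ whose graded pieces are direct sums of copies of $Q_0/\fr m_0Q_0$. This last module is Noetherian, so its $(z)$-power torsion is killed by one power of $(z)$. The same then holds for $Q$, by left exactness of $\Gamma_z$.
\end{proof}

The next lemma is the standard argument for reflexive sheaves, compare \cite{Ser66}.

\begin{lemma}\label{lemma: bidual finite}
Let $\sM$ be a finitely presented $\cO_{U_m}$-module. Then $\rH^0(U_m,\sM^{\vee\vee})$ is a finite $R$-module. If $n\geq3$, then $\rH^1(U_m,\sM^{\vee\vee})$ is a finite $\Lambda$-module.
\end{lemma}

\begin{proof}
By coherence $\sM^\vee$ is finitely presented. As $U_m$ is quasi-affine, there is a presentation $\cO^b\to\cO^a\to\sM^\vee\to0$. Its dual identifies $\sM^{\vee\vee}$ with the kernel of a map $\cO^a\to\cO^b$, which comes from a map $\alpha\colon R^a\to R^b$. Thus $\rH^0(U_m,\sM^{\vee\vee})=\ker\alpha$ is finite over $R$. Let $I$ be the image of $\alpha$. If $n\geq3$, then
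\[ \rH^1(U_m,\sM^{\vee\vee})=\Gamma(U_m,\widetilde I)/I=\Gamma_z(R^b/I), \]
and Lemma \ref{lemma: z torsion} applies.
\end{proof}

\subsection{Biduality}\label{sec: bidual}

Call a map $u\colon M\to N$ of modules or sheaves a \emph{$c$-isomorphism} if its kernel and cokernel are killed by $\varpi^c$. In that case the formula $v(y)=\varpi^cu^{-1}(\varpi^cy)$ defines a map $v\colon N\to M$ with $uv=\varpi^{2c}$ and $vu=\varpi^{2c}$. Hence any $k^\circ$-linear functor takes $c$-isomorphisms to $2c$-isomorphisms. If two of $u$, $u'$ and $u'u$ are $c$-isomorphisms, then the third is a $2c$-isomorphism.

Let $\cT=k^\circ\tate{z,z_1^{-1}}$, so that $\cT_m=\Lambda_m[z,z_1^{-1}]$.

\begin{lemma}\label{lemma: uniform}
Let $F$ be a finitely presented $\cT$-module such that $F[1/\varpi]$ is reflexive over $\cT[1/\varpi]$. There is an integer $c$ such that, for every $m$, the biduality map $\beta\colon F_m\to (F_m)^{\vee\vee}$ over $\cT_m$ is a $c$-isomorphism.
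\end{lemma}

\begin{proof}
For a finitely presented $\cT$-module $G$ put $G^*=\Hom_\cT(G,\cT)$. There is an exact sequence
\[ 0\longrightarrow (G^*)_m\overset{\theta_G}{\longrightarrow}(G_m)^\vee\longrightarrow\Ext^1_\cT(G,\cT)[\varpi^m]\longrightarrow0. \]
The finite module $\Ext^1_\cT(G,\cT)$ has bounded torsion, so $\theta_G$ is a $c$-isomorphism with $c$ independent of $m$. The map $F\to F^{**}$ has finite torsion kernel and cokernel, so it is also a $c$-isomorphism for some $c$. Now $\theta_F^\vee\circ\beta$ is equal to the composite
\[ F_m\longrightarrow (F^{**})_m\overset{\theta_{F^*}}{\longrightarrow}((F^*)_m)^\vee, \]
and the claim follows from the remarks above.
\end{proof}

The following is a special case of Grothendieck duality. We include a direct proof because our rings need not be Noetherian.

\begin{lemma}\label{lemma: independent}
Let $T$ and $T'$ be two copies of $\cT_m$, let $T\to B\leftarrow T'$ be finite and finitely presented maps of $\Lambda_m$-algebras, and let $M$ be a $B$-module. The biduality map of $M$ over $T$ is a $c$-isomorphism if and only if the biduality map of $M$ over $T'$ is one.
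\end{lemma}

\begin{proof}
Put $\omega=\Hom_T(B,T)$. On $B$-modules we have $\Hom_T(-,T)=\Hom_B(-,\omega)$, compatibly with biduality. By symmetry, it therefore suffices to give an isomorphism of $B$-modules
\[ \omega\cong\Ext^n_{T\otimes T'}(B,T\otimes T'), \]
where the tensor product is over $\Lambda_m$.

Let $w_1,\ldots,w_n$ be the co-ordinates of $T'$, and $b_1,\ldots,b_n$ their images in $B$. The Koszul complex of the elements $w_i-b_i$ on $B[w]$ resolves $B$. Since $T$ is coherent, $B$ has a resolution by finite free $T$-modules, and so
\[ \Ext^q_{T[w]}(B[w],T[w])=\Ext^q_T(B,T)\otimes_BB[w]. \]
For any $B$-module $N$, the Koszul cohomology of the $w_i-b_i$ on $N\otimes_BB[w]$ is $N$, placed in degree $n$. The resulting spectral sequence therefore degenerates, and gives a $B$-linear isomorphism $\Ext^n_{T[w]}(B,T[w])\cong\omega$. Finally, $T\otimes T'=T[w,w_1^{-1}]$. The $\Ext$ module commutes with this localisation by coherence, and is unchanged by it because $w_1$ acts invertibly on $B$.
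\end{proof}

\section{Shells}\label{sec: shells}

In this section we study the formal schemes which occur along a strongly pseudoconcave boundary. Throughout, $n\geq2$.

\subsection{Approximate projections}

\begin{definition}
A \emph{shell} of dimension $n$ is a formal scheme $\fr S$, whose generic fibre $S$ has pure dimension $n$, together with a finite morphism
\[ f=(f_1,\ldots,f_n)\colon S_s\longrightarrow\A^n_{\kk}\setminus\{0\}. \]
\end{definition}

The open formal subschemes $\fr S^{(i)}=\{f_i\neq0\}$ are affine, since their reduced special fibres are, and they cover $\fr S$. The basic example is the completion of $\A^n\setminus\{0\}$, whose generic fibre is the subspace $\Sigma=\{\max_i|z_i|=1\}$ of the closed unit polydisc $\D^n$.

\begin{lemma}\label{lemma: lift}
Let $\fr S$ be a shell and $m\geq1$. There are an integer $N\geq1$ and sections $g_1,\ldots,g_n\in\Gamma(S_m,\cO)$ lifting $f_1^N,\ldots,f_n^N$. Any such sections define a finite and finitely presented morphism $g\colon S_m\to U_m$.
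\end{lemma}

\begin{proof}
The nilradical of $\cO_{S_m}$ is a filtered union of quasi-coherent ideals of finite type, and these are nilpotent. The $f_i$ therefore lift to $\cO_{S_m}/J$ for some nilpotent ideal $J$. By induction on the order of nilpotence, it suffices to lift a power of a section $h$ along an extension with square zero ideal $J$, under the assumption that $\{h\neq0\}$ is affine. The boundary map $\delta$ to $\rH^1(J)$ satisfies $\delta(h^N)=Nh^{N-1}\delta(h)$. Since
\[ \rH^1(J)[1/h]=\rH^1(\{h\neq0\},J)=0, \]
we have $\delta(h^N)=0$ for all large $N$.

The morphism $g$ is affine and finitely presented. On reduced subschemes it is the composite of $f$ with the $N$-th power map, which is finite. Hence $g$ is integral, and so finite.
\end{proof}

We call any such $g$ a \emph{projection of level $m$}. For the rest of this section $\fr S$ is a shell, $\sF$ is an $(S_2)$ coherent sheaf on $S$, and $\fr F$ is a torsion free coherent sheaf on $\fr S$ with generic fibre $\sF$. Such a model always exists \cite[\S5]{BL93}.

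\begin{proposition}\label{prop: key}
There is an integer $c$, depending only on $\fr S$ and $\fr F$, such that for every $m$ and every projection $g$ of level $m$:
\begin{enumerate}
\item $\varpi^c\rH^0(S_m,\fr F_m)$ is contained in a finite $\Lambda_m[z]$-submodule of $\rH^0(S_m,\fr F_m)$, where $z_i$ acts as $g_i$;
\item if $n\geq3$, then $\varpi^c\rH^1(S_m,\fr F_m)$ is contained in a finite $\Lambda_m$-submodule of $\rH^1(S_m,\fr F_m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $i$, choose once and for all lifts of $f_1,\ldots,f_n$ to the affine formal scheme $\fr S^{(i)}$. They define a map
\[ k^\circ\tate{z,z_i^{-1}}\longrightarrow\Gamma(\fr S^{(i)},\cO). \]
It is finite modulo $\varpi$, as in Lemma \ref{lemma: lift}, and hence finite. Through this map $\Gamma(\fr S^{(i)},\fr F)$ becomes a finitely presented module, which is reflexive after inverting $\varpi$ because $\sF$ is $(S_2)$. Let $c'$ be a constant given by Lemma \ref{lemma: uniform} which works for all $i$.

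Now let $g$ be any projection of level $m$, and put $\sM=g_*\fr F_m$. On each open set $z_i\neq0$, Lemma \ref{lemma: independent} compares $g$ with the map that we have fixed, and shows that $\sM\to\sM^{\vee\vee}$ is a $c'$-isomorphism. Hence multiplication by $\varpi^{2c'}$ on $\sM$ factors through $\sM^{\vee\vee}$. Since $g$ is finite, $\rH^j(S_m,\fr F_m)=\rH^j(U_m,\sM)$. By Lemma \ref{lemma: bidual finite} we can take $c=2c'$.
\end{proof}

\subsection{Finiteness of the first cohomology group}

Let $C^\bullet$ be the alternating \v{C}ech complex of $\fr F$ for the cover $\{\fr S^{(i)}\}$. Its terms are $\varpi$-adically complete and torsion free. The complex $C^\bullet/\varpi^m$ computes the cohomology of $\fr F_m$, and the complex of Banach spaces $C^\bullet[1/\varpi]$ computes that of $\sF$. Put
\[ M=\rH^0(C^\bullet)=\Gamma(\fr S,\fr F),\qquad H=\rH^1(C^\bullet). \]
For every $m$ we have an injection $H_m\hookrightarrow\rH^1(S_m,\fr F_m)$ and an exact sequence
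\begin{equation}\tag{$*$}\label{eqn: ses}
0\longrightarrow M_m\longrightarrow\rH^0(S_m,\fr F_m)\longrightarrow H[\varpi^m]\longrightarrow0.
\end{equation}

We say that $\rH^1(S,\sF)$ is \emph{Hausdorff} if $d\colon C^0[1/\varpi]\to C^1[1/\varpi]$ has closed image. The torsion submodule of $H$ is $(C^1\cap dC^0[1/\varpi])/dC^0$. By the open mapping theorem, $\rH^1(S,\sF)$ is therefore Hausdorff if and only if $H$ has bounded torsion.

\begin{lemma}\label{lemma: cramer}
If $N$ is a submodule of a finite $k^\circ$-module, then $\varpi N$ is contained in a finite submodule of $N$.
\end{lemma}

\begin{proof}
Taking a preimage, we may assume that $N$ lies in a finite free module. Let $r$ be the rank of $N$. Choose $v_1,\ldots,v_r\in N$ such that the norm of $v_1\wedge\cdots\wedge v_r$ is at least $|\varpi|$ times the supremum of all such norms. By Cramer's rule, $\varpi N\subset\sum_j k^\circ v_j$.
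\end{proof}

\begin{theorem}\label{theo: H1}
If $n\geq3$, then $\rH^1(S,\sF)$ is finite dimensional and Hausdorff.
\end{theorem}

\begin{proof}
Take $c$ as in Proposition \ref{prop: key} and $m=c+2$. A projection of level $m$ exists by Lemma \ref{lemma: lift}, so $\varpi^cH_m$ is a submodule of a finite $k^\circ$-module. Let $Z^1\subset C^1$ be the module of cocycles. By Lemma \ref{lemma: cramer} there are $\zeta_1,\ldots,\zeta_r\in Z^1$ such that
\[ \varpi^{c+1}Z^1\subset\sum_jk^\circ\zeta_j+dC^0+\varpi\cdot\varpi^{c+1}Z^1. \]
Iterating this inclusion, and using that $k^\circ$ and $C^0$ are complete and $C^1$ is separated, we obtain $\varpi^{c+1}Z^1\subset\sum_jk^\circ\zeta_j+dC^0$. So $\varpi^{c+1}H$ lies in a finite submodule of $H$. It follows that $H[1/\varpi]$ is finite dimensional and that $H$ has bounded torsion.
\end{proof}

\subsection{Filling a shell}

\begin{lemma}\label{lemma: ML}
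If $\varpi^e$ kills the torsion of $H$, then for every $m$ the image of the reduction map $\rH^0(S_{m+e},\fr F_{m+e})\to\rH^0(S_m,\fr F_m)$ is $M_m$.
\end{lemma}

\begin{proof}
On the right hand terms of (\ref{eqn: ses}), reduction from level $m+e$ to level $m$ induces multiplication by $\varpi^e$, which is zero.
\end{proof}

For a $k^\circ\tate z$-module $G$, let $G\tate{z_i^{-1}}$ be the $\varpi$-adic completion of $G[z_i^{-1}]$.

\begin{proposition}\label{prop: sections}
Suppose that $\rH^1(S,\sF)$ is Hausdorff, and that $g_1,\ldots,g_n\in\Gamma(\fr S,\cO)$ lift $f_1^N,\ldots,f_n^N$ for some $N\geq1$. Let $k^\circ\tate z$ act through the $g_i$. There is a finite $k^\circ\tate z$-submodule $G_0\subset M$ such that every finite submodule $G$ with $G_0\subset G\subset M$ satisfies
\[ \varpi^cM\subset G\qquad\text{and}\qquad G\tate{z_i^{-1}}\overset{\cong}{\longrightarrow}\Gamma(\fr S^{(i)},\fr F)\quad\text{for all }i. \]
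Here $c$ is the constant of Proposition \ref{prop: key}.
\end{proposition}

\begin{proof}
Choose $e\geq1$ such that $\varpi^e$ kills the torsion of $H$. Apply Proposition \ref{prop: key}(1) at level $c+1+e$, and reduce to level $c+1$. By Lemma \ref{lemma: ML}, we obtain a finite submodule $G_0\subset M$ with $\varpi^cM\subset G_0+\varpi^{c+1}M$. Iterating as before gives $\varpi^cM\subset G_0$.

The torsion of $H$ meets $\varpi^eH$ trivially, so it embeds in $H_e\subset\rH^1(S_e,\fr F_e)$. The latter group vanishes after inverting $z_i$, because $\fr S^{(i)}$ is affine. Inverting $z_i$ in (\ref{eqn: ses}) therefore gives
\[ M_m[z_i^{-1}]=\Gamma(\fr S^{(i)},\fr F)_m\quad\text{for all }m,\qquad\text{and so}\qquad M\tate{z_i^{-1}}=\Gamma(\fr S^{(i)},\fr F). \]
By Lemma \ref{lemma: lift}, the module $\Gamma(\fr S^{(i)},\fr F)_1$ is finite over $\Lambda_1[z,z_i^{-1}]$. Enlarge $G_0$ so that it generates this module for every $i$.

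For $G$ as in the statement, the map $G\tate{z_i^{-1}}\to M\tate{z_i^{-1}}$ is then surjective modulo $\varpi$, and hence surjective. Its kernel is killed by $\varpi^c$, since multiplication by $\varpi^c$ on $G$ factors through $M$. But $G\tate{z_i^{-1}}$ is torsion free, so the kernel is zero.
\end{proof}

\begin{theorem}\label{theo: fill}
Let $\fr S$ be a shell of dimension $n\geq2$ whose generic fibre is $(S_2)$. The following are equivalent, and both hold if $n\geq3$.
\begin{enumerate}
\item $\rH^1(S,\cO_S)$ is Hausdorff.
\item There are a finite torsion free $k^\circ\tate z$-algebra $\cA$, an integer $N\geq1$, and an isomorphism $\fr S\cong\Spf\cA\setminus V(z)$ under which each $z_i$ lifts $f_i^N$.
\end{enumerate}
When they hold, $\cA$ can be chosen with $\cA[1/\varpi]=\Gamma(S,\cO_S)$.
\end{theorem}

\begin{proof}
Assume (1), take $\fr F=\cO_{\fr S}$, and let $\varpi^e$ kill the torsion of $H$. Choose a projection of level $e+1$. By Lemma \ref{lemma: ML}, its reduction to level $1$ lifts to elements $g_1,\ldots,g_n$ of $M=\Gamma(\fr S,\cO)$.

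Let $G_0\subset M$ be given by Proposition \ref{prop: sections}. Then $A=M[1/\varpi]=\Gamma(S,\cO_S)$ is finite over $k\tate z$. The subring $M$ lies in $\varpi^{-c}G_0$, so it consists of power bounded elements of $A$. These are integral over $k^\circ\tate z$ by \cite[6.3.4, Proposition 1]{BGR84}. The $k^\circ\tate z$-subalgebra $\cA\subset M$ generated by $G_0$ is therefore finite. Proposition \ref{prop: sections}, with $G=\cA$, shows that $\fr S\to\Spf\cA$ is an isomorphism over each open set $z_i\neq0$. This proves (2) and the last assertion.

If $n\geq3$, then (1) holds by Theorem \ref{theo: H1}. It remains to deduce (1) from (2) when $n=2$. The pushforward of $\cO_S$ to $\Sigma$ is reflexive, so it is associated with the bidual of the $k\tate{z}$-module $\cA[1/\varpi]$. This bidual is projective, since $k\tate z$ is regular of dimension two. Hence $C^\bullet[1/\varpi]$ is a direct summand of a finite sum of copies of
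\[ k\tate{z_1^{\pm1},z_2}\oplus k\tate{z_1,z_2^{\pm1}}\longrightarrow k\tate{z_1^{\pm1},z_2^{\pm1}}, \]
and this map has closed image.
\end{proof}

\begin{proposition}\label{prop: properties}
Suppose that the conditions of Theorem \ref{theo: fill} hold, and let $Y\supset S$ be the affinoid space with ring of functions $A=\Gamma(S,\cO_S)$.
\begin{enumerate}
\item A closed analytic subspace of $Y$ which does not meet $S$ is finite.
\item $Y$ is $(S_2)$ of pure dimension $n$. It is normal if $S$ is, and is smooth outside a finite set if $S$ is smooth.
\item If $n\geq3$, then every $(S_2)$ coherent sheaf on $S$ extends to an $(S_2)$ coherent sheaf on $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the ring of functions on a subspace as in (1). By the maximum principle, the $z_i$ are topologically nilpotent in $B$, and hence in the image of $k\tate z$, over which $B$ is finite. The image of $k^\circ\tate z$ is then finite over $k^\circ$ modulo $\varpi$, and so finite over $k^\circ$. Thus $B$ is finite dimensional.

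Let $\sF$ be an $(S_2)$ sheaf with $\rH^1(S,\sF)$ Hausdorff, and put $P=\Gamma(S,\sF)$. By Proposition \ref{prop: sections}, $P$ is finite over $k\tate z$, and the associated sheaf on $Y$ restricts to $\sF$. The associated sheaf $\widetilde P$ on $\D^n$ is therefore reflexive over $\Sigma$, and
\[ P=\Gamma(\Sigma,\widetilde P)=\Gamma(\Sigma,\widetilde P^{\vee\vee})=P^{\vee\vee}. \]
The last equality holds because $P^{\vee\vee}$ is the kernel of a map of finite free modules and $\Gamma(\Sigma,\cO)=k\tate z$. So $P$ is reflexive over $k\tate z$.

Taking $\sF=\cO_S$, we see that $Y$ is $(S_2)$ of pure dimension $n$. The rest of (2) follows by applying (1) to the non-normal and non-smooth loci, and using Serre's criterion. Finally, (3) follows from the previous paragraph and Theorem \ref{theo: H1}.
\end{proof}

\section{Strongly pseudoconcave domains}\label{sec: concave}

We now show that a strongly pseudoconcave boundary gives rise to a shell, and attach the filling of this shell.

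\subsection{Definition and first properties}

\begin{definition}\label{defn: concave}
Let $X$ be a quasi-compact rigid space of pure dimension $n$. An open subspace $\Omega\subset X$ is a \emph{strongly pseudoconcave domain} if there are a formal model $\fr X$ of $X$ and a closed subset $Z\subset X_s$, proper over $\kk$, such that:
\begin{enumerate}
\item $\Omega=\tube Z$;
\item if $V$ is the closure of $X_s\setminus Z$, with its reduced structure, then $V\cap Z$ is the support of an effective Cartier divisor $E\subset V$ for which $\cO_V(E)|_E$ is ample.
\end{enumerate}
\end{definition}

Properness of $Z$ expresses the relative compactness of $\Omega$. Condition (2) concerns only the boundary.

\begin{example}
Let $\fr X$ be a smooth formal scheme of pure relative dimension $n$, and let $E\subset X_s$ be a proper effective divisor with ample normal bundle. Then $\tube E$ is a strongly pseudoconcave domain. We do not require that $E$, or any line bundle, lifts to $\fr X$.
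\end{example}

The next two lemmas are standard in the theory of ample normal bundles, see \cite[III.4]{Har70}.

\begin{lemma}\label{lemma: surjective}
Let $P$ be a proper scheme over a field, or a proper rigid space, and let $E\subset P$ be a projective effective Cartier divisor with ample normal bundle. Then the map $\rH^0(P,\cO(rE))\to\rH^0(E,\cO(rE)|_E)$ is surjective for $r\gg0$.
\end{lemma}

\begin{proof}
For large $r$ we have $\rH^1(E,\cO(rE)|_E)=0$, so the map $\rH^1(P,\cO((r-1)E))\to\rH^1(P,\cO(rE))$ is surjective. These spaces are finite dimensional, so the map is eventually bijective. Now use the long exact sequence.
\end{proof}

\begin{lemma}\label{lemma: projection}
Let $E\subset V$ be as in Definition \ref{defn: concave}. There are an open neighbourhood $V'$ of $E$ in $V$ and a finite morphism $f\colon V'\to\PP^n_{\kk}\setminus\{0\}$ such that the preimage of the hyperplane $\PP^n\setminus\A^n$ is the support of $E$.
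\end{lemma}

\begin{proof}
Choose a compactification $P$ of $V$, by Nagata's theorem. Since $E$ is proper, it is an effective Cartier divisor on $P$. As $\dim E\leq n-1$, for sufficiently divisible $r$ there are $n$ sections of $\cO(rE)|_E$ without common zero. By Lemma \ref{lemma: surjective} we may assume that they lift to $P$. Together with the canonical section of $\cO(rE)$, they define a morphism $u\colon P\to\PP^n$. The preimage of the hyperplane at infinity is $E$, and $u|_E$ is finite by ampleness.

Let $Q\subset\PP^n$ be the union of $u(P\setminus V)$ and the set of points over which $u$ has a fibre of positive dimension. It is closed and contained in $\A^n$, hence finite. Choose monic polynomials $h_i\in\kk[z_i]$, all of the same positive degree, which vanish on $Q$. They define a finite endomorphism $h$ of $\PP^n$ with $h^{-1}(\A^n)=\A^n$ and $h(Q)\subset\{0\}$. Take $f=h\circ u$ and $V'=f^{-1}(\PP^n\setminus\{0\})$.
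\end{proof}

\subsection{The compactification theorem}

\begin{theorem}\label{theo: main}
Let $X$ be a quasi-compact $(S_2)$ rigid space of pure dimension $n\geq3$, and let $\Omega\subset X$ be a strongly pseudoconcave domain. There are a quasi-compact open neighbourhood $X'$ of $\overline\Omega$, an open immersion of $X'$ into a proper rigid space $\widehat X$, and an affinoid open $Y\subset\widehat X$, such that
\[ \widehat X=X'\cup Y\qquad\text{and}\qquad\Omega=\widehat X\setminus\overline Y. \]
The space $\widehat X$ is $(S_2)$ of pure dimension $n$. It is normal if $X$ is, and is smooth outside a finite set if $X$ is smooth.
\end{theorem}

\begin{proof}
Choose $\fr X$, $Z$, $V$ and $E$ as in Definition \ref{defn: concave}, and $V'$ and $f$ as in Lemma \ref{lemma: projection}. The subsets
\[ Z\cup V'=X_s\setminus(V\setminus V')\qquad\text{and}\qquad V'\setminus E=(Z\cup V')\setminus Z \]
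are open in $X_s$. Let $\fr X'\supset\fr S$ be the corresponding open formal subschemes. Then $X'$ contains the closed set $\mathrm{sp}^{-1}(Z)$, and hence $\overline\Omega$. The morphism $f$ makes $\fr S$ into a shell.

Choose $\cA$ and $N$ as in Theorem \ref{theo: fill}, with $\cA[1/\varpi]=\Gamma(S,\cO_S)$. Put $\fr Y=\Spf\cA$, and let $\widehat{\fr X}$ be obtained by gluing $\fr X'$ and $\fr Y$ along $\fr S$. We must check that $\widehat{\fr X}$ is separated and proper, and we can do so on the reduced special fibre.

This fibre is the union of the two closed subsets $Z$ and $W=V'\cup Y_s$. Give them their reduced structures. Define $W\to\PP^n$ to be $z$ on $Y_s$, and to be $f$ followed by the $N$-th power map on $V'$. These agree on $V'\cap Y_s=S_s$. The preimages of $\A^n$ and $\PP^n\setminus\{0\}$ are $Y_s$ and $V'$ respectively, and the morphism is finite over each of these open sets. Hence $W$ is finite over $\PP^n$. A finite type scheme which is the union of two proper closed subschemes is separated and proper, so $\widehat X$ is proper.

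We have $Y=\mathrm{sp}^{-1}(\widehat X_s\setminus Z)$, so $\widehat X\setminus\overline Y$ is the interior of $\mathrm{sp}^{-1}(Z)$, which is $\Omega$. The remaining assertions follow from Proposition \ref{prop: properties}(2).
\end{proof}

\begin{remark}\label{rem: main}
\begin{enumerate}
\item The proof gives an integral statement: $\fr X'$ becomes a proper formal scheme after adding finitely many closed points to its special fibre.
\item The proof applies when $n=2$, provided that $\rH^1(S,\cO_S)$ is Hausdorff.
\item If $X$ is smooth and $k$ has characteristic zero, then $X'$ is an open subspace of a \emph{smooth} proper rigid space. Indeed, by \cite{Tem08} the finitely many singular points of $Y$ can be resolved by a blow-up supported on them.
\end{enumerate}
\end{remark}

\subsection{Complements of affinoids}\label{sec: complements}

Let $X$ be a proper rigid space and $Y\subset X$ an affinoid open. By \cite[Theorem 5.1]{Tem00}, proved for discretely valued $k$ in \cite{Lut90}, there is an affinoid open $Y'\supset\overline Y$ in which $Y$ is a relatively compact Weierstrass domain. Take affinoid generators of $\cO(Y')$ which have norm $<1$ on $Y$, and add small multiples of the functions defining $Y$. This gives a closed immersion $x=(x_1,\ldots,x_r)\colon Y'\hookrightarrow\D^r$ such that
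\[ Y=Y'\cap\{|x_j|\leq\rho_j\text{ for all }j\},\qquad\rho_j\in|k^\times|^{\mathbb Q},\quad\rho_j<1. \]

\begin{proposition}\label{prop: converse}
If $X$ is equidimensional, then $X\setminus\overline Y$ is a strongly pseudoconcave domain in $X$.
\end{proposition}

\begin{proof}
We first construct a model of $Y'$. Choose $b\geq1$ and $a_j\in k^\circ$ with $|a_j|=\rho_j^b$, and put $a=\prod_ja_j$. Let $\fr Y'$ be the blow-up of the ideal $(a,ax_1^b/a_1,\ldots,ax_r^b/a_r)$ in the formal spectrum of the image of $k^\circ\tate x\to\cO(Y')$. The chart $\fr U$ on which $a$ generates this ideal has generic fibre $Y$. The $x_j$ vanish on $U_s$, so the closure $V_1$ of $U_s$ is a closed subscheme of $\PP^r_{\kk}$. Moreover, $V_1\setminus U_s$ is the support of a hyperplane section $E_1$.

Next we extend this model to $X$ without changing $\fr U$. The closed set $X\setminus Y'$ is quasi-compact, so it lies in a quasi-compact open $X''\subset X\setminus\overline Y$. Let $I$ be a finitely generated open ideal on $\fr Y'$ with zero set $Y'_s\setminus U_s$. By quasi-compactness, $X''\cap Y'$ lies in $\{|I|^t\leq|\varpi|\}$ for some $t$. After blowing up $I^t+(\varpi)$, this last set is the generic fibre of an open formal subscheme disjoint from $\fr U$.

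By Raynaud's theory \cite[\S\S8.2, 8.4]{Bos14}, some admissible blow-up of this open formal subscheme can be glued to a model of $X''$ along a common model of $X''\cap Y'$. Extend its centre to a coherent open ideal on the whole model of $Y'$ which is trivial on $\fr U$, blow up, and glue. We obtain a model $\fr X$ of $X$ containing $\fr U$. Put $Z=X_s\setminus U_s$. It is proper, and $\tube Z=X\setminus\overline Y$.

The closure $V$ of $U_s$ in $X_s$ is obtained from $V_1$ by two blow-ups with centres outside $U_s$. If $\pi$ is such a blow-up of $V_1$, with exceptional divisor $F$, then for large $t$ the divisor $t\pi^*E_1-F$ is ample and effective, with support the complement of $U_s$. Applying this twice gives the required divisor $E$.
\end{proof}

\section{Finiteness of coherent cohomology}\label{sec: coh}

The cohomology of a strongly pseudoconcave domain differs from that of its compactification by cohomology supported in the filling. In this section we estimate the latter.

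\subsection{Cohomology with support in an affinoid}

\begin{proposition}\label{prop: supports}
Let $X$ be a proper rigid space, $Y\subset X$ an affinoid open, and $\sF$ a coherent sheaf on $X$. If $\sF$ has depth $\geq q$ at all but finitely many classical points, then $\rH^i_{\overline Y}(X,\sF)$ is finite dimensional for $i<q$. If there are no exceptional points, these groups vanish.
\end{proposition}

\begin{proof}
Use the notation of \S\ref{sec: complements}. Put $T=k\tate x$ and $P=\Gamma(Y',\sF)$, and let $B\subset\D^r$ be the closure of $\{|x_j|\leq\rho_j\text{ for all }j\}$. By excision,
\[ \rH^i_{\overline Y}(X,\sF)=\rH^i_B(\D^r,\widetilde P). \]

We claim that $K=\bR\Gamma_B(\D^r,\cO)$ is concentrated in degree $r$. This is the \v{C}ech computation used for the compactly supported cohomology of polydiscs in \cite{vdP92} and \cite[\S5.1]{AL20}. The complement of $B$ is covered by the open sets $W_j=\bigcup_{\rho>\rho_j}\{|x_j|\geq\rho\}$. Their intersections $W_J$ are quasi-Stein, so they have no higher coherent cohomology \cite{Kie67b}. Hence $K$ is the complex with $\bigoplus_{|J|=p}\cO(W_J)$ in degree $p$, where $W_\emptyset=\D^r$. Decompose Laurent series according to the set $I$ of variables with negative exponent. The $I$-part of $\cO(W_J)$ is zero unless $I\subset J$, and is then independent of $J$. So the $I$-part of $K$ is acyclic unless $I=\{1,\ldots,r\}$, which proves the claim.

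Since $T$ is regular, $P$ is a perfect complex. With $L=\bR\Hom_T(P,T)$, we get
\[ \bR\Gamma_B(\D^r,\widetilde P)=\bR\Hom_T(L,K). \]
The complex $\bR\Hom_T(\tau^{\leq r-q}L,K)$ lies in degrees $\geq q$. By the Auslander--Buchsbaum formula, $\tau^{>r-q}L$ is supported at the exceptional points. Thus $\bR\Hom_T(\tau^{>r-q}L,K)$ is obtained by applying $\bR\Gamma_B$ to a perfect complex supported at these points. It has finite dimensional cohomology, and is zero if there are no such points.
\end{proof}

\subsection{The Andreotti--Grauert theorem}

The following is the analogue, for strongly pseudoconcave domains, of the finiteness theorem of \cite{AG62}.

\begin{corollary}\label{cor: AG}
In the situation of Theorem \ref{theo: main}, let $\sF$ be an $(S_2)$ coherent sheaf on $X'$. Then $\sF$ extends to an $(S_2)$ coherent sheaf $\widehat\sF$ on $\widehat X$, and $\rH^0(\widehat X,\widehat\sF)=\rH^0(\Omega,\sF)$. If $\sF$ has depth $\geq q$ at every classical point, then $\rH^i(\Omega,\sF)$ is finite dimensional for $i\leq q-2$.
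\end{corollary}

\begin{proof}
Since $X'\cap Y=S$, the extension exists by Proposition \ref{prop: properties}(3). It has depth $\geq2$ at every classical point. The locus where it has depth $<q$ is a closed analytic subset which does not meet $X'$, so it is finite by Proposition \ref{prop: properties}(1). Now apply Proposition \ref{prop: supports} and Kiehl's finiteness theorem to the exact sequence
\[ \rH^i_{\overline Y}(\widehat X,\widehat\sF)\to\rH^i(\widehat X,\widehat\sF)\to\rH^i(\Omega,\sF)\to\rH^{i+1}_{\overline Y}(\widehat X,\widehat\sF).\qedhere \]
\end{proof}

\section{A counter-example in dimension two}\label{sec: counter}

In this section we show that the hypothesis $n\geq3$ is necessary over every ground field. As in the complex counter-examples \cite{Ros65,AS70}, we take a cover of a neighbourhood of a curve. The use of an \'etale cover for this purpose is familiar from formal geometry, compare \cite[Chapter V]{Har70}.

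\subsection{A cover of the tube around a plane cubic}

\begin{theorem}\label{theo: counter}
There are a smooth quasi-compact rigid surface $X$ over $k$ and a strongly pseudoconcave domain $\Omega\subset X$ which admits no open immersion into a proper rigid space.
\end{theorem}

\begin{proof}
If $\operatorname{char}\kk\neq2$, put $\ell=2$ and let $\mathcal C\subset\PP^2_{k^\circ}$ be the cubic $y^2=x^3-x$. Otherwise put $\ell=3$ and let $\mathcal C$ be the cubic $y^2+y=x^3$. In both cases $\mathcal C$ is an elliptic curve over $k^\circ$, the prime $\ell$ is invertible in $k^\circ$, and the point $(0,0)$ has order $\ell$. The line bundle $\cO((0,0)-\infty)$, with a trivialisation of its $\ell$-th power, defines an \'etale $\mu_\ell$-torsor over $\mathcal C$. Let $F$ be the cubic form defining $\mathcal C$, and let $C$ be its generic fibre.

Let $\fr T$ be the chart of the formal blow-up of $\PP^2$ in $(F,\varpi)$ on which $\varpi$ generates this ideal. Locally it is given by an equation $\varpi u=F$. It is smooth, its special fibre is the total space of $\cO(3)|_{C_s}$, and the divisor $u=0$ is the completion of $\mathcal C$. Pull our torsor back from $C_s$ to $T_s$. By topological invariance of the \'etale site, it lifts uniquely to a $\mu_\ell$-torsor $\pi\colon\fr X\to\fr T$, which restricts to the original torsor along $u=0$. On generic fibres we have
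\[ \pi_*\cO_X=\bigoplus_{j=0}^{\ell-1}L^j,\qquad L^\ell\cong\cO_T,\qquad L|_C\not\cong\cO_C. \]
The preimage $Z\subset X_s$ of the zero section is a proper divisor whose normal bundle $\pi^*\cO(3)$ is ample. So $\Omega=\tube Z$ is a strongly pseudoconcave domain. It is the preimage of an open neighbourhood of $C$ in $T$, and contains the curve $C'=\pi^{-1}(C)$.

We claim that, for every $d\geq0$, any section $s$ of $L(d)$ on a neighbourhood of $C$ vanishes on $C$. Since line bundles on $\PP^2$ have no first cohomology, the map
\[ \rH^0(\PP^2,\cO(\ell d))\longrightarrow\rH^0(\PP^2,\cO(\ell d)/F^t) \]
is bijective when $3t>\ell d$. By GAGA on the infinitesimal neighbourhoods of $C$, there is therefore a form $P$ of degree $\ell d$ which agrees with $s^\ell$ to all orders along $C$.

Suppose that $s|_C\neq0$, so that $P\neq0$. Let $P_1$ be an irreducible factor of $P$, of multiplicity $e$. It vanishes at some closed point of $C$. The completed local ring of $\PP^2$ at this point is factorial. In this ring $P$ is a unit times an $\ell$-th power, while $P_1$ is square free by excellence, and is coprime to the other irreducible factors of $P$. Hence $\ell$ divides $e$. It follows that $P=aG^\ell$ for some $a\in k^\times$ and some form $G$ of degree $d$. The sections $s|_C$ and $G|_C$ then have the same divisor, so $L|_C$ is trivial. This contradiction proves the claim.

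Now suppose that $\Omega$ is open in a proper rigid space $\widehat X$. The curve $C'$ is proper, so it is an effective Cartier divisor on $\widehat X$, and $\cO(C')|_\Omega\cong\pi^*\cO(3)$. By Lemma \ref{lemma: surjective}, for large $r$ every element of
\[ \rH^0(C',\pi^*\cO(3r))=\bigoplus_{j=0}^{\ell-1}\rH^0(C,L^j(3r)) \]
extends to $\widehat X$, and in particular to $\Omega$. The summand with $j=1$ is non-zero by Riemann--Roch, and this contradicts the claim.
\end{proof}

By Remark \ref{rem: main}(2), the shell attached to this domain is a smooth shell of dimension two for which $\rH^1(S,\cO_S)$ is not Hausdorff. Thus the conditions of Theorem \ref{theo: fill} can fail when $n=2$.

\end{document}
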